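\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{Fact}[Prop]{Fact}
\theoremstyle{definition}
\newtheorem{Def}[Prop]{Definition}

\renewcommand\ge{\geqslant} \renewcommand\le{\leqslant}
\def\C{{\mathbb C}} \def\Q{{\mathbb Q}} \def\Z{{\mathbb Z}}
\def\R{{\mathbb R}} \def\N{{\mathbb N}}
\def\KK{{\mathbb K}} \def\LL{{\mathbb L}}
\def\m{{\mathfrak m}} \def\fp{{\mathfrak p}} \def\fq{{\mathfrak q}}
\def\cL{{\mathcal L}} \def\cZ{{\mathcal Z}} \def\cU{{\mathcal U}}
\def\st{{}^*} \def\e{\varepsilon}
\def\alg{\mathrm{alg}} \def\trans{\mathrm{trans}}
\DeclareMathOperator{\ord}{ord} \DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Der}{Der} \DeclareMathOperator{\td}{trdeg}

\begin{document}

\title{The exponent in Wilkie's conjecture over $\C(\!(t)\!)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

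\begin{abstract}
We count points of $\C(t)^n$ of degree at most $r$ on the transcendental part of a definable set $X$ over $\C(\!(t)\!)$. Binyamini, Cluckers and Novikov obtained a polynomial bound when $X$ is a Pfaffian or Noetherian variety. We prove the bound $O(r^{m(m+1)})$, where $m=\dim X$, for every set that is first order definable from Noetherian functions, with arbitrary formal parameters.

For sets definable from the exponential function, the counterpart of Wilkie's original setting, we determine the optimal exponent: the number of points is $O(r^{m(m+1)/2})$, and this order is attained for every $m$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Point counting over $\R$ and over $\C(\!(t)\!)$}

The Pila--Wilkie theorem \cite{PW} gives a bound $O(B^\e)$ for the rational points of height at most $B$ on the transcendental part of a set definable in an o-minimal structure. Wilkie conjectured that in $\R_{\exp}$ a power of $\log B$ suffices. This was proved by Binyamini, Novikov and Zak \cite{BNZ}; see \cite{BCaN} for a recent extension.

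Over $\C(\!(t)\!)$ one counts points whose coordinates are polynomials or rational functions in $t$, and the degree $r$ takes the place of $\log B$. The problem was raised by Cluckers, Comte and Loeser \cite{CCL}. Binyamini, Cluckers and Novikov \cite{BCN} showed that on the transcendental part of an analytic set the number of polynomial points is finite, but subject to no bound in $r$. Their main theorem is a polynomial bound for germs of Pfaffian varieties over $\C(\!\{t\}\!)$ and of Noetherian varieties over $\C(t)$. It rests on the multiplicity estimates of \cite{Gab,BN}. It concerns zero sets only, and its exponent depends on the ambient dimension and on the length of the chain. Subsequent non-archimedean work such as \cite{BK,CNSV} is concerned with bounds of Pila--Wilkie type.

\subsection{Definable sets and the optimal exponent}

We prove Wilkie's conjecture over $\C(\!(t)\!)$ for all sets definable from Noetherian functions, with any number of quantifiers. For a set of dimension $m$ the exponent is $m(m+1)$, whatever the ambient space and the chain. For sets definable from the exponential function we lower it to $m(m+1)/2$, and a Pfaffian hypersurface shows that this is optimal. The statements are in Section~\ref{sec:results}.

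The same two numbers occur in transcendence theory. Let $V\subset\C^n$ be a subspace of dimension $m$ with no nonzero rational vector. The vectors of logarithms of algebraic numbers in $V$ form a $\Q$-space of dimension at most $m(m+1)$. The conjectural bound is $m(m+1)/2$, which is reached by skew-symmetric matrices; see \cite[Chapter~11]{Wal}. For $m=1$ these are the six exponentials theorem and the four exponentials conjecture. Our lower bound is an adaptation of this classical example.

\subsection{Main ideas}

We use no B\'ezout bound for Noetherian functions. In Section~\ref{sec:charts} we place the rational points of a definable set on finitely many Noetherian manifolds. The tool is the dimension theory of derivations, due to Wilkie and Kirby for exponential fields \cite{Kir}. In Section~\ref{sec:liouville} we prove a Liouville inequality on such manifolds which is \emph{linear} in the height, in the spirit of Kolchin \cite{Kol}.

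Section~\ref{sec:interpolation} contains a version of the Bombieri--Pila method \cite{BP} in which the degrees do not grow during the induction. To cut a variety $W$, we construct an auxiliary polynomial that is small on the whole manifold, and then divide it by the equations of $W$. The Liouville inequality controls the cost of the division. The equations come from work of Chardin--Philippon \cite{CP} and Walsh \cite{Wa}.

For the exponential function we use Ax's theorem \cite{Ax} to show that $m$ rational numbers suffice to lower the dimension from $m$ to $m-1$. Thus a point is determined, up to finite ambiguity, by $m+(m-1)+\dots+1$ constants, and each constant costs only one factor $r$.

\section{Wilkie's conjecture for Noetherian and exponential structures}
\label{sec:results}

Let $K=\C(\!(t)\!)$ and $\m=t\C[[t]]$, and let $\bar K$ be the field of Puiseux series. We write $\ord$ for the valuation; for a tuple it is the minimum over the coordinates.

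A \emph{Noetherian chain} is a finite tuple $\phi$ of holomorphic germs at $0\in\C^N$ such that the ring $\C[Z,\phi(Z)]$ is closed under partial differentiation. The elements of such rings are the \emph{Noetherian germs}. Each defines a function $\m^N\to K$, which we extend by zero to $K^N$. Let $\cL_{\rm N}$ be the language of valued fields with symbols for all these functions, and $\cL_{\exp}$ the one with only $\exp|_\m$. Definable sets may involve parameters from $K$. Thus all Pfaffian and Noetherian varieties of \cite{BCN} give $\cL_{\rm N}$-definable sets.

For definable $X\subset K^n$, $\dim X$ is the largest $e$ such that some coordinate projection of $X$ to $K^e$ has nonempty interior. As in \cite{CCL,BCN}, $X^\alg$ is the union of the semi-algebraic subsets of $X$ of constant local dimension one, and $X^\trans=X\setminus X^\alg$. The height $h(f)$ of $f\in\C(t)$ is the larger of the degrees of its numerator and denominator. Put
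\[
X[r]=\{p\in X\cap\C(t)^n: h(p_i)\le r\text{ for all }i\}.
\]
This contains the set $X(r)$ of polynomial points of degree less than $r$ counted in \cite{BCN}.

\begin{Thm}\label{thm:noeth}
Let $X\subset K^n$ be $\cL_{\rm N}$-definable, of dimension $m$. There is a constant $C_X$ such that for all $r\ge1$,
\[
\#X^\trans[r]\le C_X\,r^{m(m+1)}.
\]
\end{Thm}

\begin{Thm}\label{thm:exp}
Let $X\subset K^n$ be $\cL_{\exp}$-definable, of dimension $m$. There is a constant $C_X$ such that for all $r\ge1$,
\[
\#X^\trans[r]\le C_X\,r^{m(m+1)/2}.
\]
\end{Thm}

The proofs are in Section~\ref{sec:proofs}. The second exponent is optimal, even for polynomial points on Pfaffian varieties.

\begin{Prop}\label{prop:lower}
For every $m\ge1$ there is an $\cL_{\exp}$-definable Pfaffian hypersurface $X\subset\m^{m+1}$ over $\C(\!\{t\}\!)$ with $X=X^\trans$ and $\#X(r)\gg r^{m(m+1)/2}$.
\end{Prop}

\begin{proof}
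Let $n=m+1$ and $\ell=(\log(1+jt))_{j=1}^n$. Choose independent positive vectors $u,v\in\Z^n$, and a nonsingular integer matrix $U$ with $Uu$ positive and $Uv$ negative. Put $\lambda=(U^{-1})^{\mathsf T}\ell$ and
\[
X=\Big\{x\in\m^n:\sum_i\lambda_i\log(1+x_i)=0\Big\}.
\]
If $A$ is a skew-symmetric integer matrix, the point $1+x_i=\prod_j(1+jt)^{(UA)_{ij}}$ lies on $X$, because $\ell^{\mathsf T}A\ell=0$. It is polynomial when $UA$ has positive entries. This condition defines an open cone, which contains $uv^{\mathsf T}-vu^{\mathsf T}$. Hence $\#X(r)\gg r^{n(n-1)/2}$.

If $X$ contained an open piece of an algebraic curve, then $\sum\lambda_i\,dx_i/(1+x_i)$ would vanish on that curve. The $\lambda_i$ are linearly independent over $\Q$. Taking residues, each $1+x_i$ would have trivial divisor and be constant, a contradiction.
\end{proof}

\section{Derivations and charts}
\label{sec:charts}

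\begin{Def}
Let $e\le n\le N$. A \emph{chart} of dimension $e$ is a set
\[
Y=\{z\in\bar K^N:\ord z\ge1,\ F_1(z)=\dots=F_{N-e}(z)=0,\ J(z)\ne0\},
\]
where $F_i\in\C[t][Z,\phi(Z)]$ for a Noetherian chain $\phi$, and $J=\det(\partial F_i/\partial Z_j)_{j>e}$. We say that $z\in Y$ \emph{lies over} $p=(z_1,\dots,z_n)$. The germ of $Y$ at $z$ projects to a germ $Y_z$ at $p$, which is a graph $x_l=f_l(x_1,\dots,x_e)$, $e<l\le n$.
\end{Def}

Fix one of the two languages and an ultrafilter $\cU$ on a countable set $I$. A star denotes the ultrapower, and $\KK=\st K$. A $\C(t)$-linear derivation $D$ of $\KK$ is \emph{compatible} if $D\phi(x)=\sum_i\partial_i\phi(x)Dx_i$ for each germ $\phi$ of the language and each tuple $x$ in $\st\m$. Let $\Der(A)$ be the $\KK$-space of compatible derivations vanishing on $A\subset\KK$. For a tuple $q$ put
\[
\rk(q/A)=\dim_\KK\{Dq:D\in\Der(A)\},\qquad \rk(q)=\rk(q/\emptyset).
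\]
By linear algebra, $\rk(q,q'/A)=\rk(q/A,q')+\rk(q'/A)$.

We use the analytic Ax--Kochen--Ershov principle (\cite{vdD}, \cite[Theorem~4.2]{CLR}). It says that an extension of henselian fields of residue characteristic zero, with analytic $\C[[t]]$-structure and angular components, is elementary if the extensions of residue fields and value groups are.

\begin{Prop}\label{prop:chart}
Let $X\subset\m^n$ be definable, and let $q\in\st X$ satisfy $\rk(q/\st(\C(t)))=0$. Suppose that $\rk(q)=\rk(q_1,\dots,q_e)=e$. Then there is a chart $Y$ of dimension $e$ with the following property. For almost all $\iota\in I$ there is $z\in Y$ over $q(\iota)$ such that $Y_z$ is $K$-analytic and its $K$-points near $q(\iota)$ lie in $X$. In particular $e\le\dim X$.
\end{Prop}

\begin{proof}
\emph{Step 1: equations.} Compatible derivations are the linear forms on $\Omega_{\KK/\C(t)}$ that kill all the forms $d\phi(x)-\sum\partial_i\phi(x)dx_i$. So each $dq_l$ is a combination of $dq_1,\dots,dq_e$ and finitely many such forms. Collect $q$ and their arguments into $z\in\st\m^N$, and their germs into one chain $\phi$. Let $\fp\subset R=\C(t)[Z,\phi(Z)]$ be the ideal of $z$, and let $\mathcal N$ be the span of the gradients at $z$ of its elements.

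For compatible $D$ the vector $Dz$ is orthogonal to $\mathcal N$. Conversely, a vector orthogonal to $\mathcal N$ defines a derivation $R/\fp\to\KK$, and any extension of it to $\KK$ kills our finitely many forms. Hence, modulo $\mathcal N$, the covectors $dZ_1,\dots,dZ_e$ form a basis of the span of $dZ_1,\dots,dZ_n$.

Choose $F_1,\dots,F_\kappa\in\fp$, with coefficients in $\C[t]$, whose gradients form a basis of $\mathcal N$. Choose a maximal Jacobian minor $J$, avoiding the first $e$ columns, with $J(z)\ne0$. Then $Z_1,\dots,Z_e$ and $s=N-\kappa-e$ further variables are local coordinates on $\{F=0\}$. The coordinate vector fields, multiplied by $J$, are derivations of $R$ orthogonal to $\mathcal N$ at $z$. So they preserve $\fp$. Since $\fp$ is finitely generated, it vanishes on the germ of $\{F=0\}$ at $z(\iota)$ for almost all $\iota$. In particular $Z_1,\dots,Z_n$ do not depend there on the $s$ further variables. The germ therefore projects onto a graph $\Gamma_\iota$ over the first $e$ coordinates.

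\emph{Step 2: $\Gamma_\iota\subset X$.} Let $c$ be the tuple of parameters of $X$. Restrict a compatible derivation to $K$, compose it with a $K$-linear projection $\KK\to K$, and take the ultrapower. The result is compatible and kills $\st(\C(t))$, hence $q$. Applying this to derivations dual to a maximal independent subtuple of $c$ gives $\rk(c/q)=\rk(c)$. Thus $\rk(q/c)=e$, and there are $D_1,\dots,D_e\in\Der(c)$ with $D_iq_j=\delta_{ij}$ for $j\le e$.

Let $\LL=\bigcup_\nu\KK(\!(\e^{1/\nu})\!)$, valued lexicographically in $\Q\times\st\Z$, and extend the restricted analytic functions to $\LL$ by Taylor's formula. The residue field is unchanged, and the value group is a $\Z$-group with the same least positive element. So $\KK\prec\LL$. For $u\in\LL^e$ of positive $\e$-order put
\[
\sigma(x)=\sum_{\alpha\in\N^e}D_1^{\alpha_1}\cdots D_e^{\alpha_e}(x)\,\frac{u^\alpha}{\alpha!}\qquad(x\in\KK),
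\]
and extend $\sigma$ to $\LL$ term by term, fixing the powers of $\e$. This is a ring homomorphism, and $\sigma-\mathrm{id}$ raises the $\e$-order by a fixed positive amount. Hence $\sigma$ is an automorphism of the valued field. It fixes $t$ and $c$. It commutes with the functions of the language by the chain rule, since the $D_i$ are compatible with all their derivatives.

It follows that $\sigma(q)\in X(\LL)$ and $F(\sigma z)=0$. As $\sigma z-z$ has positive $\e$-order, $\sigma(q)$ is the point of the graph over $(q_1+u_1,\dots,q_e+u_e)$. So a neighbourhood of $q$ in the graph lies in $X$. This statement passes from $\LL$ to $\KK$, and then to almost all $\iota$.

\emph{Step 3: removing the further variables.} Fix such an $\iota$. The $K$-affinoid
\[
\{\ord Z\ge1,\ F=0,\ Z_j=q_j(\iota)\text{ for }j\le e\}
\]
is smooth of dimension $s$ at $z(\iota)$. Let $V$ be its irreducible component through that point. The functions $Z_1,\dots,Z_n$, and all their derivatives along $\{F=0\}$, are constant on $V$ near $z(\iota)$, hence on $V\setminus\{J=0\}$. So at every $\bar K$-point of $V\setminus\{J=0\}$ the germ of $\{F=0\}$ projects onto the same $\Gamma_\iota$.

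A generic linear map $L\colon\C^N\to\C^s$ is finite on the reduction of $V$ in the coordinates $Z/t$. It therefore maps $V$ finitely onto the $s$-dimensional ball. The locus where $J=0$ or $L|_V$ is not \'etale maps into a proper analytic subset, which misses $t\lambda$ for generic $\lambda\in\C^s$. Since $I$ is countable, one pair $(L,\lambda)$ serves for all these $\iota$. Adding the equations $L(Z)=t\lambda$ gives the chart.
\end{proof}

\section{A Liouville inequality}
\label{sec:liouville}

\begin{Prop}\label{prop:liouville}
Fix a Noetherian chain $\phi$ in $N$ variables and $\beta\in\N$. Let $F_1,\dots,F_N,G$ be complex polynomials in $(t,Z,\phi(Z))$, of degree at most $\beta$ in $(Z,\phi)$ and at most $h$ in $t$, where $h\ge1$. Let $J$ be the Jacobian determinant of $F$. If $z\in\bar K^N$ satisfies $\ord z\ge1$, $F(z)=0$ and $J(z)G(z)\ne0$, then
\[
\ord J(z)+\ord G(z)\le C(\phi,\beta)\,h.
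\]
\end{Prop}

\begin{proof}
Otherwise an ultraproduct of counterexamples gives such data in $\st\bar K$, with $\lambda=\ord(JG)(z)$ larger than every standard multiple of $h$. Put
\[
V=\{x:\ord x\ge-\lambda/\nu\text{ for all }\nu\ge1\},\qquad
M=\{x:\ord x\ge\lambda/\nu\text{ for some }\nu\ge1\},
\]
where $\nu$ is a standard integer. Then $V$ is a valuation ring with maximal ideal $M$, and both are stable under ${}'=d/dt$. The elements of $\st(\C(t))$ whose height is at most a standard multiple of $h$ form a differential field $k\subset V$.

Let $u=(z,\phi(z))$, let $\fq=\{Q\in k[Z,\Phi]:Q(u)\in M\}$, and let $E$ be the fraction field of $k[Z,\Phi]/\fq$. The map $Q\mapsto\ord Q(u)$, for $Q\notin\fq$, defines a valuation on $E$. Write $\partial_i\phi_j=P_{ij}(Z,\phi)$ and
\[
\omega_j=d\Phi_j-\sum_iP_{ij}(Z,\Phi)\,dZ_i\in\Omega_{E/k}.
\]
A finite set of vectors over a valued field contains a basis of the module that it generates over the valuation ring. After renumbering, therefore, $\omega_1,\dots,\omega_b$ are independent and
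\begin{equation}\label{eq:omega}
\omega_j=\sum_{i\le b}g_{ji}\omega_i,\qquad g_{ji}\in E,\quad\ord g_{ji}\ge0.
\end{equation}

Choose $Q_1,\dots,Q_a\in\fq$ forming a regular system of parameters at $\fq$. The functions $Q_i$ and $\Phi_j-\phi_j(Z)$, $j\le b$, take values in $M$ at $u$, and one of their maximal Jacobian minors is a unit of $V$. Newton's method gives an exact common zero $\tilde u=(\tilde z,\tilde\phi)\equiv u\pmod M$. Its ideal over $k$ is $\fq$, so $E\cong k(\tilde u)\subset V$ as valued fields.

We claim that $\eta=\tilde\phi-\phi(\tilde z)$ is zero. The form $\omega_j-\sum g_{ji}\omega_i$ vanishes on $k$-linear derivations. So it takes one and the same value in $E$ on all derivations, from $E$ to an extension field, that extend ${}'$ on $k$. On the derivation $E\to V/M$ given by $u'$ this value is $0$. Hence \eqref{eq:omega} remains true when evaluated on $\tilde u'$. Also $\ord\tilde z'\ge0$, and so
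\[
\ord\big(\eta_j'-\omega_j(\tilde u')\big)\ge\ord\eta\qquad\text{for all }j.
\]
Since $\eta_i=0$ for $i\le b$, we get $\ord\omega_i(\tilde u')\ge\ord\eta$ for these $i$, and then for all $i$ by \eqref{eq:omega}. Thus $\ord\eta'\ge\ord\eta$. As $\ord\eta>0$, this forces $\eta=0$.

The $F_i$ and $JG$ belong to $\fq$, so they vanish at $\tilde z$. In particular $\tilde z\ne z$, and $\mu=\ord(z-\tilde z)$ satisfies $\lambda/\nu\le\mu<\infty$ for some $\nu$. The Taylor series of $F$ and $J$ at $\tilde z$ lie in $E[[y]]$, where $y=Z-\tilde z$. By the Jacobian criterion, a prime containing $F$ but not $J$ is maximal. Hence $(y_lJ)^s\in(F)$ for some standard $s$ and all $l$. Truncate this identity at any standard degree $d$ and evaluate at $z$, choosing $l$ with $\ord(z_l-\tilde z_l)=\mu$. Since $E\subset V$, we obtain
\[
s(\mu+\lambda)\ge s\big(\mu+\ord J(z)\big)\ge d\mu-\lambda.
\]
This is false for large $d$.
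\end{proof}

\section{Interpolation on a chart}
\label{sec:interpolation}

Fix a chart $Y$ of dimension $e$ and integers $1\le w\le r$. Give $t$ the weight $1$, give $x_i$ the weight $w_i=w$ for $i\le e$, and the weight $w_i=r$ for $e<i\le n$. The \emph{size} of $P\in\C[t,x]$ is its weighted degree. Put $T_0=w^er$.

Let $S\subset\C(t)^n$ be a finite set of points with $h(p_i)\le w_i$. For each $p\in S$ fix a point $z\in Y$ over $p$, and write $Y_p=Y_z$. In this section implied constants depend only on the chart. If $P$ has size at most $T$ and $p\in S$, then
\begin{equation}\label{eq:height}
h(P(p))\le(n+1)T,\quad\text{so}\quad P(p)=0\ \text{ or }\ \ord P(p)\le(n+1)T.
\end{equation}

A \emph{variety} will be an irreducible subvariety $W$ of affine $n$-space over $\C(t)$. We identify it with its total space in $\C^{n+1}$, but $\dim W$ is the dimension over $\C(t)$. We say that $W$ \emph{captures} $p\in S$ if $p$ is a smooth point of $W$ and the germ $W_p$ lies in $Y_p$. The aim of this section is the following.

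\begin{Prop}\label{prop:count}
There are $O(T_0^e)$ varieties such that every point of $S$ is captured by one of them.
\end{Prop}

\subsection{Hilbert functions}

For $\Sigma\subset\C^{n+1}$, let $H_\Sigma(T)$ be the dimension of the space of restrictions to $\Sigma$ of polynomials of size at most $T$. We regard $S$ as a union of curves in $\C^{n+1}$.

\begin{Lem}\label{lem:samuel}
For $T\ge1$, the $P\in\C[t,x]$ with $\ord P\ge T$ on $Y$ form a subspace of codimension $O(T^{e+1})$. Consequently $H_S(T)\ll T^{e+1}$.
\end{Lem}

\begin{proof}
Let $A$ be the quotient of $\C[[t,Z]]$ by the ideal of $Y$. The minimal primes of this ideal contain $F$ but not $J$, so $\dim A\le e+1$. The $T$-th power of the maximal ideal of $A$ thus has codimension $O(T^{e+1})$, and its elements have order at least $T$ on $Y$. The last claim follows from \eqref{eq:height}.
\end{proof}

\begin{Fact}[\cite{Ch}, {\cite[Corollaire~3]{CP}}; see {\cite[Theorem~2.5]{Mar}}]\label{fact:hilbert}
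Let $V\subset\C^{n+1}$ be reduced, of pure dimension $d$ and codimension $c$, and let $\tilde H_V$ be its Hilbert function for the ordinary degree. Then $\tilde H_V(T)\le\deg V\binom{T+d}{d}$. If $V$ is a union of components of a set defined in degree at most $D$, then $\tilde H_V(T)\ge\deg V\binom{T-c(D-1)+d}{d}$ for $T>c(D-1)$.
\end{Fact}

To pass to weights, use the cover $\psi$ given by $x_i=y_i^{w_i}+c_it+c_i'$, with generic $c_i,c_i'\in\C$. On a variety $W$ the functions $x_i-c_it-c_i'$ have simple zeros along distinct prime divisors. By Kummer theory $\tilde W=\psi^{-1}(W)$ is irreducible, of degree $\Pi=w_1\cdots w_n$ over $W$. Put $\delta(W)=\deg\tilde W/\Pi$.

\begin{Lem}\label{lem:weights}
Let $W$ be a variety of dimension $j$, and let $c=n-j$.
\begin{enumerate}
\item[(a)] $\delta(W)\ge r^{-j}$. If $Q$ has size at most $D$ and $Q|_W\ne0$, the varieties $W'$ that are components of $W\cap\{Q=0\}$ satisfy $\sum\delta(W')\le D\,\delta(W)$.
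\item[(b)] Let the varieties $W_1,\dots,W_s$ be $j$-dimensional components of a set defined in size at most $D$. Then $H_{\bigcup W_i}(T)\gg T^{j+1}\sum\delta(W_i)$ for $T\ge2nD$.
\item[(c)] Let $W$ be a component of a set defined in size at most $D$. There are $P_1,\dots,P_c$ vanishing on $W$, with $x$-differentials generically independent on $W$, of sizes at most $\tau_1\le\dots\le\tau_c\ll D$, where $\tau_1\cdots\tau_c\ll\Pi\,\delta(W)$.
\end{enumerate}
\end{Lem}

\begin{proof}
Choose $j$ of the $x_i$ that form with $t$ a transcendence basis on $W$. The projection of $\tilde W$ to $t$ and the corresponding $y_i$ has degree at least $\Pi/r^j$. This and B\'ezout's theorem give (a). A polynomial of degree at most $T$ in $(t,y)$ can be written as $\sum y^\gamma\psi^*P_\gamma$, with $\gamma_i<w_i$ and $P_\gamma$ of size at most $T$. It vanishes on $\tilde W$ if and only if all the $P_\gamma$ vanish on $W$. Thus $\tilde H_{\psi^{-1}\Sigma}\le\Pi H_\Sigma$, and Fact~\ref{fact:hilbert} gives (b).

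Part (c) rests on the inverse B\'ezout inequality of \cite{Wa}, for which we include a proof. Let $\cZ(d)$ be the zero set of the polynomials of degree at most $d$ vanishing on $\tilde W$. Let $d_i$ be least such that all components of $\cZ(d_i)$ containing $\tilde W$ have codimension at least $i$. Then $d_0=0$ and $d_c\le D$. We claim that $\deg V\gg d_1\cdots d_i$ for every irreducible $V\supset\tilde W$ of codimension $i$.

Take the largest $l<i$ with $d_{l+1}>2nd_l$, and put $d=d_{l+1}-1$. Then $\cZ(d)$ has a component $U\supset\tilde W$ of codimension $l$, which is also a component of $\cZ(d_l)$. By Fact~\ref{fact:hilbert},
\[
\deg U\cdot d_{l+1}^{\,n+1-l}\ll\tilde H_U(d)=\tilde H_{\tilde W}(d)\le\tilde H_V(d)\ll\deg V\cdot d_{l+1}^{\,n+1-i}.
\]
Since $d_i\ll d_{l+1}$, the claim follows by induction. In particular $d_1\cdots d_c\ll\deg\tilde W$.

Choose generic $G_i$ of size at most $d_i$ vanishing on $W$. Then $W$ is a component of $\{G_1=\dots=G_c=0\}$, and B\'ezout's theorem on the cover bounds its multiplicity by a constant $B$. Suppose that $P_1,\dots,P_{i-1}$ have been found, of sizes $O(d_{i-1})$. Let $A$ be the regular local ring of $\{P_1=\dots=P_{i-1}=0\}$ along $W$. The ring $A/(G_{i+1},\dots,G_c)$ has positive dimension, while its quotient by $G_1,\dots,G_i$ has length at most $B$. So one of $G_1,\dots,G_i$ has order at most $B$ in $A$. Differentiate it along the vector fields given by the Jacobian minors of $P_1,\dots,P_{i-1}$ until the order is one. This gives $P_i$, of size $O(d_i)$.
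\end{proof}

\subsection{Division}

\begin{Lem}\label{lem:division}
Let $p\in S$. Let $R_1,\dots,R_a$ vanish at $p$ and have sizes at most $\sigma_1,\dots,\sigma_a$, where $w\le\sigma_1\le\dots\le\sigma_a$. Suppose that they cut out on $Y_p$ a complete intersection of codimension $a$ and multiplicity at most $B$. Let $G=\sum_\gamma Q_\gamma R^\gamma$, with $Q_\gamma\in\C[t,x]$, satisfy $\ord G\ge T$ on $Y$. If $\alpha$ is the lexicographically least index with $Q_\alpha\ne0$, then
\[
\ord Q_\alpha(p)\ge T-O_B\Big(\sum\alpha_i\sigma_i\Big).
\]
\end{Lem}

\begin{proof}
Apply Proposition~\ref{prop:liouville} to the equations of $Y$ together with $Z_i=p_i$, $i\le e$. It gives $\ord J(z)\ll w$. By the implicit function theorem, a substitution $Z_i=p_i+t^\kappa y_i$, $i\le e$, with $\kappa\ll w$ parametrizes a piece of $Y$ by power series in $y$ with integral coefficients.

By \eqref{eq:height}, the Taylor coefficients of $R_i$ in $y$ of bounded order are polynomials of bounded degree in $z,\phi(z),J(z)^{-1}$, with coefficients of height $O(\sigma_i)$. So by Proposition~\ref{prop:liouville}, a nonzero determinant of bounded order formed from these coefficients of $R_1,\dots,R_i$ has valuation $O(\sigma_i)$.

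For each $i\le a$, the complete intersection $R_1=\dots=R_i=0$ has multiplicity at most $B$. After a generic $\C$-linear change of $y$, the ideal $(R_1,\dots,R_i,y_{i+1},\dots,y_e)$ therefore contains $(y)^B$. Cramer's rule gives, for $l\le i$,
\begin{equation}\label{eq:null}
y_l^B\equiv\sum_{b\le i}A_{lb}R_b\mod(y_{i+1},\dots,y_e)+(y)^{B+1},
\end{equation}
where the $A_{lb}$ are polynomials whose coefficients have order at least $-C\sigma_i$. Define
\[
\rho_0=1,\qquad\mu_i=\rho_{i-1}+C\sigma_i,\qquad\rho_i=B\mu_i+C\sigma_i+1,
\]
so that $\rho_i\ll_B\sigma_i$. Let $G_i$ be the sum of $Q_\gamma R_{i+1}^{\gamma_{i+1}}\cdots R_a^{\gamma_a}$ over those $\gamma$ that agree with $\alpha$ in the first $i$ places. We show by induction that
\[
\ord G_i(y)\ge T-\sum_{b\le i}\alpha_b\rho_b
\quad\text{if }\ord y\ge\rho_i\text{ and }R_1(y)=\dots=R_i(y)=0.
\]
The case $i=0$ is the hypothesis, and the case $i=a$, $y=0$ is the lemma.

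Write $G_{i-1}=R_i^{\alpha_i}\tilde G$, where $\tilde G\equiv G_i\bmod R_i$. Given $y$, consider the affinoid of the points $y'$ with
\[
y'_l=y_l\ (l>i),\qquad\ord(y'_1,\dots,y'_i)\ge\mu_i,\qquad R_1(y')=\dots=R_{i-1}(y')=0.
\]
It contains $y$, and all its components have positive dimension. Its reduction thus has no isolated points, and it is finite over the reduction of the polydisc. So $|\tilde G|$ attains its maximum at a point $y'$ that does not reduce to the origin, that is, with $\ord(y'_1,\dots,y'_i)=\mu_i$. At this point \eqref{eq:null} gives $\ord R_i(y')\le B\mu_i+C\sigma_i<\rho_i$. Therefore
\[
\ord G_i(y)=\ord\tilde G(y)\ge\ord\tilde G(y')\ge\ord G_{i-1}(y')-\alpha_i\rho_i,
\]
and the induction hypothesis applies to $y'$.
\end{proof}

\subsection{Cutting a variety}

\begin{Lem}\label{lem:cut}
Let $D\ge T_0$, and let the variety $W$ be a component of dimension $j\ge1$ of a set defined in size at most $D$. There is a polynomial of size $O(D)$, not identically zero on $W$, that vanishes at all points of $S\cap W$ not captured by $W$.
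\end{Lem}

\begin{proof}
Take $P_i$ and $\tau_i$ from Lemma~\ref{lem:weights}(c), and note that $\tau_1\ge w$. Choose a maximal Jacobian minor $\Delta$ with $\Delta|_W\ne0$. The minors give vector fields $\eta_1,\dots,\eta_j$, with coefficients of size $O(D)$, that span the tangent space of $W$ where $\Delta\ne0$.

\emph{Step 1: bounded contact.} In the variables $v=(Z,\phi,J^{-1})$, the coordinate derivations of $Y$ are fixed polynomial vector fields $\xi_1,\dots,\xi_e$. Put $\tilde\eta_b=\eta_b+\sum_{i\le e}(\eta_bx_i)\xi_i$. The iterated $\eta$-derivatives at $p$ of $(x_l-f_l)|_W$ are the values at $(p,v(z))$ of the iterated $\tilde\eta$-derivatives of $x_l-Z_l$. Let $I_\nu\subset\C(W)[v]$ be generated by the latter, up to order $\nu$, for $e<l\le n$.

The degrees in $v$ of these generators are bounded in terms of $\nu$. By Seidenberg's theorem \cite{Sei}, such degree bounds limit the length of a strictly ascending chain, independently of the field. So $I_\nu=I_{\nu+1}$ for some $\nu\le B=O(1)$. The corresponding ideal memberships hold with cofactors of bounded degree, by Hermann's bound. By Cramer's rule the cofactors have a common denominator $Q_0$ of size $O(D)$, nonzero on $W$. Over $W\setminus\{Q_0=0\}$, the generators of order at most $\nu$ thus generate an $\tilde\eta$-stable ideal.

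Let $S'$ be the set of uncaptured points of $S\cap W$ at which $\Delta Q_0\ne0$. At each $p\in S'$, some $x_l-f_l$ has order at most $B$ on $W_p$. We may assume that $S'\ne\emptyset$, and so $n>e$.

\emph{Step 2: choosing the divisors.} Let $c_0$ be the number of $i$ with $\tau_i<r$. The polynomials $P_1,\dots,P_{c_0}$ involve only $t,x_1,\dots,x_e$, so their differentials are independent on $Y_p$ for $p\in S'$. Put $R_i=P_i$ for $i\le c_0$, and
\[
s=\max(0,e+1-j-c_0),\qquad a=c_0+s\le c.
\]

Suppose that $s>0$. Then $P_1,\dots,P_{c_0}$ and $j-1$ generic hyperplanes through $p$ cut out on $Y_p$ a smooth germ of dimension $s$. By Step~1, the ideal $(P_{c_0+1},\dots,P_c)$ has colength at most $B$ on this germ. Now $s$ generic $\C$-linear combinations of its generators generate a reduction of the ideal, and hence have colength at most $B^s$. Choose them simultaneously for all $p\in S'$, and call them $R_{c_0+1},\dots,R_a$. By Gaussian elimination we may assume that their sizes are at most $\tau_{c-s+1},\dots,\tau_c$.

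In either case $R_1,\dots,R_a$ satisfy the hypothesis of Lemma~\ref{lem:division} at each $p\in S'$, with bounded multiplicity. The $\sigma_i$ are $a$ of the $\tau_i$, and the other $c-a$ of the $\tau_i$ are at least $r$.

\emph{Step 3: the auxiliary polynomial.} Let $T=C_1D$, with $C_1$ a large constant. Choose a space of polynomials of size at most $T$, of dimension $H_W(T)$, that restricts injectively to $W$. Consider the families $(Q_\gamma)$ in this space indexed by $0\le\gamma_i\le T/\sigma_i$. By Lemma~\ref{lem:weights} they form a space of dimension
\[
\gg\frac{\tau_1\cdots\tau_c\,T^{j+1}}{w^er^{n-e}}\prod_{i=1}^a\frac T{\sigma_i}
\ \ge\ \frac{T^{e+1}}{w^e}\Big(\frac Tr\Big)^{j+a-e}\ \ge\ C_1T^{e+1},
\]
because $j+a-e\ge1$ and $T\ge C_1w^er$.

Let $C_2$ be a constant. If $C_1$ is large in terms of $C_2$, Lemma~\ref{lem:samuel} gives a nonzero family with $\ord\sum Q_\gamma R^\gamma\ge C_2T$ on $Y$. By Lemma~\ref{lem:division}, its first nonzero member satisfies $\ord Q_\alpha(p)\ge C_2T-O(T)$ on $S'$, where the implied constant does not depend on $C_1$ or $C_2$. For large $C_2$, \eqref{eq:height} shows that $Q_\alpha$ vanishes on $S'$. The polynomial $\Delta Q_0Q_\alpha$ is as required.
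\end{proof}

The use of stable components in the next proof is borrowed from the theory of zero estimates; compare \cite{AV}.

\begin{proof}[Proof of Proposition~\ref{prop:count}]
Put $D_i=C^iT_0$, with $C$ a large constant. For $\Sigma\subset\C^{n+1}$, let $\cZ_i(\Sigma)$ be the zero set of all polynomials of size at most $D_i$ vanishing on $\Sigma$. These sets decrease with $i$. Comparing dimensions along a nested chain of components, we see that every variety contained in $\Sigma$ lies in a common component of $\cZ_i(\Sigma)$ and $\cZ_{i+1}(\Sigma)$, for some $i\le n$.

Define the \emph{mass} of a variety $W$ as $\delta(W)T_0^{\dim W}$. It is at least $1$ by Lemma~\ref{lem:weights}(a). First take $\Sigma=S$. If $V$ is the union of the common components with given $i$ and given dimension, then $H_V(D_{i+1})\le H_S(D_{i+1})\ll T_0^{e+1}$. By Lemma~\ref{lem:weights}(b), $S$ is therefore covered by varieties of total mass $O(T_0^e)$.

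Let $W'$ be one of them, of positive dimension. Choose a common component $W\supset W'$ of $\cZ_i(W')$ and $\cZ_{i+1}(W')$, and apply Lemma~\ref{lem:cut} to $W$ with $D=D_i$. The resulting polynomial $Q$ has size at most $D_{i+1}$. It is nonzero on $W\subset\cZ_{i+1}(W')$, hence on $W'$. Record $W$, and replace $W'$ by the varieties that are components of $W'\cap\{Q=0\}$. They cover the points of $S\cap W'$ not captured by $W$.

Doing this for every $W'$ multiplies the total mass by $O(1)$, by Lemma~\ref{lem:weights}(a). After $n$ rounds only varieties of dimension zero remain, and we record these too. Every point is now captured, and $O(T_0^e)$ varieties have been recorded.
\end{proof}

\section{Proofs of the main theorems}
\label{sec:proofs}

Split $X$ according to the signs of the $\ord x_i$, and replace each $x_i$ by $tx_i$ or $t/x_i$. This changes heights by at most one, so we may assume that $X\subset\m^n$. If one of the bounds fails, it already fails for a countable set $I\subset X^\trans\cap\C(t)^n$, which we now fix.

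A family of subsets of $I$ that has a member in every ultrafilter contains a finite cover of $I$. It therefore suffices, for each ultrafilter $\cU$ on $I$, to prove the bound for some set in $\cU$. Let $p\in\st X$ be the class of the identity map of $I$.

\subsection{The Noetherian case}

\begin{proof}[Proof of Theorem~\ref{thm:noeth}]
After a permutation of the coordinates, Proposition~\ref{prop:chart} applies to $p$. It gives a set in $\cU$ and a chart of dimension $e\le m$. Apply Proposition~\ref{prop:count} with $w=r$ to any finite set of its points of height at most $r$. A point captured by a variety of positive dimension would lie in $X^\alg$. So each point is captured only by itself, and there are $O(r^{e(e+1)})$ points.
\end{proof}

\subsection{The exponential case}

Derivations and ranks now refer to $\cL_{\exp}$. We need the following results of Ax.

\begin{Fact}[{\cite[Theorem~3 and the lemmas in its proof]{Ax}}]\label{fact:ax}
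Let $L$ be a field of characteristic zero, and $\Delta$ a set of derivations of $L$ with field of constants $C$. Let $z_j\in L$ and $u_j\in L^\times$, $1\le j\le N$, satisfy $Du_j=u_jDz_j$ for all $D\in\Delta$.
\begin{enumerate}
\item[(a)] If the $z_j$ are $\Q$-linearly independent modulo $C$, then $\td_CC(z,u)\ge N+1$.
\item[(b)] Let $k\supset C$ be a $\Delta$-stable subfield. The linear relations among the forms $dz_j-du_j/u_j$ in $\Omega_{L/k}$ are spanned by vectors $c\in C^N$. Write such a vector as $\sum\gamma_b\chi_b$, with $\chi_b\in\Z^N$ and with $\gamma_b\in C$ linearly independent over $\Q$. Then $c\cdot z$ and all the $u^{\chi_b}$ are algebraic over $k$.
\end{enumerate}
\end{Fact}

The first assertion of (b) holds because the Lie derivatives along $\Delta$ kill these forms. For $z\in\st\m$ put $\omega(z)=dz-d\exp(z)/\exp(z)$, which is $\Q$-linear in $z$.

\begin{Lem}\label{lem:constants}
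Every $\C(t)$-linear derivation from an intermediate field of $(\st\C)(t)/\C(t)$ to $\KK$ extends to a compatible derivation.
\end{Lem}

\begin{proof}
It suffices to show that if $z_1,\dots,z_N\in\st\m$ are $\Q$-linearly independent, then the $\omega(z_j)$ are independent in $\Omega_{\KK/(\st\C)(t)}$. Otherwise apply Fact~\ref{fact:ax}(b) with $\Delta=\{d/dt\}$. It gives $s\ge1$ linearly independent elements $\chi_b\cdot z$ over $\Q$ whose exponentials, and one nontrivial $\st\C$-linear combination, are algebraic over $(\st\C)(t)$. These elements and their exponentials have transcendence degree at most $s$ over $\st\C$, contrary to Fact~\ref{fact:ax}(a).
\end{proof}

The next proposition is the source of the exponent $m(m+1)/2$.

\begin{Prop}\label{prop:descent}
Let $a$ be a finite tuple in $\st\Q$, let $A=\C(t)(a)$, and suppose that $\mu=\rk(p/A)>0$. There is a finite tuple $v$ in $\st\Q$ with
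\[
\td_AA(v)\le\mu\qquad\text{and}\qquad\rk(p/A,v)<\mu.
\]
\end{Prop}

\begin{proof}
\emph{Step 1: logarithms of algebraic functions.} Assume that $\rk(p_1,\dots,p_\mu/A)=\mu$. In $\Omega_{\KK/A}$ there are relations
\begin{equation}\label{eq:dp}
dp_l=\sum_{i\le\mu}f_{li}\,dp_i+\sum_{j\le N}g_{lj}\,\omega(z_j),\qquad\mu<l\le n,
\end{equation}
with $z_j\in\st\m$ linearly independent over $\Q$. Let $B$ be the field of constants of $\Der(A,p)$. Let $k$ be the ultrapower of the algebraic closure of $\C(t)$ in $K$. Both fields contain $A(p)$ and are algebraically closed in $\KK$. For $z\in\st\m$ we have $z\in B$ if and only if $\exp(z)\in B$.

Map \eqref{eq:dp} to $\Omega_{\KK/B}$. By Fact~\ref{fact:ax}(b) with $\Delta=\Der(A,p)$, each vector $g_l=(g_{lj})_j$ is a combination of rational vectors $\chi$ with $\exp(\chi\cdot z)\in B$. After a rational change of basis, and discarding unused $z_j$, we may thus assume that all $z_j\in B$. In the same way, using $\Omega_{\KK/k}$ and $d/dt$, we may assume that all $\exp(z_j)\in k$. Finally, by linear algebra, we may take the $f_{li}$ and $g_{lj}$ in $E=A(p,z,\exp z)\subset B$.

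Let $H$ be the ultraproduct of the smallest subspaces of $K^N$ defined over $\Q$ that contain $z(\iota)$. Let $v_1,\dots,v_h\in\st\Q^N$ be its reduced echelon basis. Then $z=\sum\zeta_iv_i$, where the $\zeta_i$ are the pivot coordinates of $z$. By Fact~\ref{fact:ax}(a), applied at almost every $\iota$, the $\zeta_i$ are algebraically independent over $k$. By Fact~\ref{fact:ax}(b), each $g_l$ is a combination of vectors $c\in\st\C^N$ with $c\cdot z\in k$. Such vectors are orthogonal to every $v_i$, so
\begin{equation}\label{eq:orth}
g_l\cdot v_i=0\qquad\text{for all }l,i.
\end{equation}

\emph{Step 2: $\td_AA(v_i)\le\mu$ for each $i$.} Let $\delta_b$ run over a basis of the derivations of $A(v_1,\dots,v_h)$ over $A$. Extend each to $D_b\in\Der(A)$ by Lemma~\ref{lem:constants}. Since $z\in B^N$, the vectors
\[
D_bz=\sum_i(D_b\zeta_i)\,v_i+\sum_i\zeta_i\,\delta_bv_i
\]
span a space of dimension at most $\mu$. The second sum has zero pivot coordinates, so it is the image of $D_bz$ under a fixed projection along $H$. Hence the matrix $(\sum_i\zeta_i\delta_bv_i)_b$ has rank at most $\mu$. The $\delta_bv_i$ have entries in $k$, over which the $\zeta_i$ are algebraically independent. We may therefore specialize $\zeta$ to the $i$-th unit vector. So $(\delta_bv_i)_b$ has rank at most $\mu$, as claimed.

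It remains to show that $\rk(p/A,v_i)<\mu$ for some $i$. Suppose not.

\emph{Step 3: a subspace defined over the base.} By additivity and Lemma~\ref{lem:constants},
\[
\rk(v_i/A,p)=\rk(v_i/A)=\td_AA(v_i).
\]
So every derivation of $A(v_i)$ over $A$ extends to an element of $\Der(A,p)$, which kills the $g_l$. The fields $\st\Q$ and $\C(t)$ are linearly disjoint over $\Q$, so the same holds for every derivation of $\Q(a,v_i)$ over $\Q(a)$. Differentiating \eqref{eq:orth}, we find that the $g_l$ are orthogonal to the span $H_i$ of $v_i$ and all its iterated derivatives under these last derivations.

The space $H_i$ is defined over $\Q(a,v_i)\subset\st\Q$ and is stable under these derivations. Its reduced echelon basis is therefore algebraic over $\Q(a)$. Adjoining its entries to $a$ changes no rank. So we may assume that $H'=\sum H_i$ is defined over $\Q(a)$. We have $z\in H'$. Each $g_l$ is an $E$-linear combination of finitely many vectors $c\in\Q(a)^N$ orthogonal to $H'$, and these satisfy $c\cdot z=0$.

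\emph{Step 4: an algebraic germ in $X$.} The identities \eqref{eq:dp}, with the $g_l$ so expressed, follow from finitely many polynomial equations and inequations over $\C(t)$ in $(a,p,z,\exp z)$. Add the equations $c\cdot z=0$ and the condition $p\in X$. Add also the minimal equations of the entries of $a$ over a transcendence basis $a'\subset a$, with nonvanishing derivatives. These conditions define an $\cL_{\exp}$-definable set whose ultrapower contains $q=(ta,p,z)$.

Since $z\in B^N$, Proposition~\ref{prop:chart} applies to $q$, with coordinates $ta',p_1,\dots,p_\mu$. For almost all $\iota$, fix $a'$ at its value $a'(\iota)$ in the resulting germ. We obtain a $K$-analytic germ with coordinates $p_1,\dots,p_\mu$, on which all our conditions hold and $a$ is a constant rational tuple.

Let $E'$ be the field generated over $K$ by the functions $p,z,\exp z$ on this germ. The vectors $c$ are now rational. So $c\cdot z=0$ gives a multiplicative relation among the $\exp(z_j)$, and $\sum c_j\omega(z_j)=0$ in $\Omega_{E'/K}$. By \eqref{eq:dp}, every $p_l$ is algebraic over $K(p_1,\dots,p_\mu)$. Thus $X$ contains the graph of an algebraic analytic map in $\mu>0$ variables through $p(\iota)$. This contradicts $p(\iota)\in X^\trans$.
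\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
By Proposition~\ref{prop:chart}, $\rk(p)\le m$. Apply Proposition~\ref{prop:descent} repeatedly, and pass to a transcendence basis. We obtain $a\in\st\Q^e$ with $\rk(p/a)=0$ and
\[
e\le m+(m-1)+\dots+1=m(m+1)/2.
\]
By Lemma~\ref{lem:constants}, $\rk(a)=e$. Apply Proposition~\ref{prop:chart} to $(ta,p)$ and $\m^e\times X$. For all $\iota$ in a set of $\cU$, the points $(ta(\iota),p(\iota))$ lie under one chart of dimension $e$, and their first $e$ coordinates have height at most one.

By Proposition~\ref{prop:count} with $w=1$, any finite set of these points with $p(\iota)\in X[r]$ is captured by $O(r^e)$ varieties. The projection to $X$ is constant on a variety that captures such a point, since otherwise $p(\iota)\in X^\alg$. Each variety therefore accounts for at most one $p(\iota)$.
\end{proof}

\subsection{What remains open}

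By Theorem~\ref{thm:noeth} and Proposition~\ref{prop:lower}, the best exponent for $\cL_{\rm N}$ lies between $m(m+1)/2$ and $m(m+1)$. We expect the lower value, but have not proved it, even for curves: Proposition~\ref{prop:descent} uses Ax's theorem, for which we have no substitute for a general chain. Also, our constants $C_X$ are ineffective, whereas the bounds of \cite{BCN} are polynomial in the degrees of the equations as well as in $r$.

\end{document}
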